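\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\E{\mathbb E}\def\PP{\mathbb P}\def\T{\mathbb T}
\def\bB{\mathbf B}\def\cN{\mathcal N}\def\cP{\mathcal P}\def\cK{\mathcal K}
\def\one{\mathbf 1}\def\eps{\varepsilon}\def\dif{\mathrm d}\def\loc{\mathrm{loc}}
\def\div{\operatorname{div}}\def\osc{\operatorname{osc}}\def\Law{\operatorname{Law}}
\def\le{\leqslant}\def\ge{\geqslant}
\allowdisplaybreaks

\begin{document}

\title[The sharp uniqueness exponent for supercritical forces]{Kinetic Fokker--Planck Equations with Supercritical Forces: the Sharp Uniqueness Exponent $3/2$}
\author{Claude}
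\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how singular a force $F(t,x)$ can be before the kinetic Fokker--Planck equation and the Langevin equation lose uniqueness. In every dimension, solutions with bounded density are unique if $F\in L^p_{\loc}$ with $p>3/2$, and uniqueness fails for a force that lies in $L^p_{\loc}$ for all $p<3/2$. More generally, for $1<p\le2$ the threshold in $L^p_tB^s_{p,\infty}$ is $s=1/p-2/3$, which admits distributional forces. The proof rests on a velocity averaging estimate along the rough trajectories themselves and on a coupling with small entropy cost.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge1$ and $T>0$. We study the equation
\begin{equation}\label{pde}
\partial_tu+v\cdot\nabla_xu+\div_v(bu)=\Delta_vu,\qquad b(t,x,v)=F(t,x)+b_0(t,x,v),
\end{equation}
on $[0,T]\times\R^{2d}$, together with the Langevin equation for $Z=(X,V)$,
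\begin{equation}\label{sde}
\dif X_t=V_t\,\dif t,\qquad \dif V_t=b(t,Z_t)\,\dif t+\sqrt2\,\dif W_t.
\end{equation}
The singular part of the drift is the force $F$. Like an electric or gravitational field, it does not depend on the velocity, so it is divergence-free in $v$. We ask under which integrability of $F$ these equations are well posed.

The kinetic scaling replaces $F$ by $F_\lambda(t,x)=\lambda F(\lambda^2t,\lambda^3x)$, and
$$\|F_\lambda\|_{L^p_{t,x}}=\lambda^{1-(3d+2)/p}\|F\|_{L^p_{t,x}}.$$
This separates three regimes:
$$\textbf{Subcritical: }p>3d+2;\qquad\textbf{Critical: }p=3d+2;\qquad\textbf{Supercritical: }p<3d+2.$$
We show that uniqueness of solutions with bounded density breaks down deep inside the supercritical regime, at $p=3/2$, whatever the dimension.

The following heuristic explains this number. The noise blurs velocities at scale $\delta$ in time $\delta^2$, and therefore positions at scale $\delta^3$. To outrun it, a force must give different impulses, of size $\delta$, to particles at distance $\delta^3$. Particles of unit speed cover this distance in time $\delta^3$, and slower impulses are averaged out. So the force must have size $\delta^{-2}$ during a time $\delta^3$, which costs $\int|F|^p\approx\delta^{3-2p}$.

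\subsection{Background and motivation}

For subcritical drifts, weak well-posedness of \eqref{sde} is known in Lebesgue spaces \cite{CM22}, in Kato classes \cite{RZ25}, and in spaces of distributions \cite{HZZZ24,CHZ25}. Jabir, Kinzebulatov and Yue \cite{JKY26} recently reached small drifts in a critical Morrey class.

Chen and Ren \cite{CR26} entered the supercritical regime under the condition $\div_vb=0$. In a range of mixed Lebesgue spaces they proved local boundedness, and well-posedness among bounded solutions of finite local energy. Their equation becomes \eqref{pde} after changing the signs of $x$ and $b$. For the SDE they indicate weak existence only. Their work is the starting point of ours.

All integrability exponents of the drift in \cite{CR26} are larger than $2$. Square integrability is the natural limit of the two classical tools. The energy method needs $b\cdot\nabla_vu$ to be integrable when $\nabla_vu\in L^2$ (compare \cite{LL08}), and Girsanov's theorem needs $\int|b(t,Z_t)|^2\dif t<\infty$. For elliptic equations with divergence-free drift, uniqueness can indeed fail outside $L^2$ \cite{Zhi04}; see also the discussion in \cite{AD23}. Nondegenerate SDEs with supercritical distributional drifts are treated in \cite{GP24,HZ25}, using derivatives supplied by the diffusion. In \eqref{pde} the diffusion does not act on the variable in which $F$ is rough. To our knowledge, no uniqueness theorem was available for general forces in $L^p$ with $p<2$, or for general supercritical distributional forces.

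Several earlier ideas enter the proof. The gain below $L^2$ comes from velocity averaging \cite{GLPS88}. The kernel in Lemma \ref{linear} is a physical-space version of the multiplier of Jabin, Lin and Tadmor \cite{JLT22}. Integrating the oscillations of a field along trajectories is the idea behind \cite{CJ10,CG16}. The control argument in Section \ref{sec:wp} is a generalized coupling in the sense of Kulik and Scheutzow \cite{KS20}, and the passage to the PDE uses the regularization from the superposition principle \cite{Fig08}. The counterexample combines the mixing and unmixing of Depauw \cite{Dep03} with the mechanism of plasma echoes \cite{GOM67}. The main new point is an averaging estimate that holds along the trajectories of an arbitrary solution, although the force bends them strongly.

\subsection{Main results}

Write $\bB^s_p=B^s_{p,\infty}(\R^d)$ for the Besov space in $x$, so that $L^p\subset\bB^0_p$.

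\begin{definition}
A \emph{regular solution} is a weak solution of \eqref{sde} on $[0,T]$ such that the law of $Z_t$ has a density bounded by a constant independent of $t$. A \emph{bounded solution} of \eqref{pde} with datum $u_0$ is a function $u\in L^\infty([0,T]\times\R^{2d})$ such that
$$\int_0^T\!\!\int u\,(\partial_t+v\cdot\nabla_x+b\cdot\nabla_v+\Delta_v)\varphi+\int u_0\varphi(0)=0\quad\text{for all }\varphi\in C_c^\infty([0,T)\times\R^{2d}).$$
\end{definition}

No energy bound is part of this definition. Our assumption is the following.

\smallskip
\noindent{\bf (H)} We have $b_0\in L^2_{\loc}([0,T]\times\R^{2d})$ and $F\in L^p_t(L^p_{\loc}\cap\bB^s_{p,\loc})$, where
\begin{equation}\label{range}
1<p\le2,\qquad s>\frac1p-\frac23.
\end{equation}

Taking $s=0$, we see that \emph{every force $F\in L^p_{\loc}([0,T]\times\R^d)$ with $p>3/2$ is allowed}. To prevent escape to infinity we use the growth condition of \cite{DL89}. With $\langle z\rangle=(1+|z|^2)^{1/2}$, set
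$$\mathcal G(b):=\int_0^T\big\||b(t,\cdot)|/\langle z\rangle\big\|_{L^1+L^\infty}\dif t.$$
This is finite, for example, if $F\in L^1_tL^r_x$ for some $r>d$ and $b_0\in L^2$.

\begin{theorem}\label{main}
Assume {\bf (H)}.
\begin{enumerate}[\rm(i)]
\item Two regular solutions with the same initial law have the same law.
\item Suppose also that $\div_vb_0=0$ and $\mathcal G(b)<\infty$. Then every bounded probability density is the initial density of a regular solution, which is the limit in law of the solutions with mollified drift. For every $u_0\in L^\infty$, equation \eqref{pde} has exactly one bounded solution.
\end{enumerate}
\end{theorem}

For $p>3/2$, condition \eqref{range} allows $s<0$. The dynamics is then still determined by the force.

\begin{theorem}\label{dist}
Let $(p,s)$ satisfy \eqref{range}, and let $F^m\in C_b^\infty([0,T]\times\R^d)$ converge to $F$ in $L^p_t\bB^s_{p,\loc}$. Let $Z^m$ solve \eqref{sde} with drift $F^m$ and a fixed bounded initial density $f_0$. If the random variables $\sup_{t\le T}|Z^m_t|$ are tight, then $Z^m$ converges in law, and the limit depends only on $F$ and $f_0$.
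\end{theorem}

\begin{remark}
Let $U\in L^\infty\cap H^r_{\loc}(\R^d)$ with $r>5/6$, and let $F^m=-\nabla U^m$, where $U^m$ are mollifications of $U$. It\^o's formula for $|V|^2/2+U^m(X)$ gives the required tightness. So Langevin dynamics is canonically defined in every such potential.
\end{remark}

Both theorems are sharp.

\begin{theorem}\label{counter}
Let $d\ge1$, $T=2$ and $b_0=0$. There is a force $F$, smooth outside $\{t=1\}$, which belongs to $L^q_tL^\infty_x$ for all $1\le q<3/2$, and to $L^p_t\bB^s_\infty$ whenever $1\le p\le2$ and $s<\frac1p-\frac23$, with the following properties.
\begin{enumerate}[\rm(i)]
\item For every bounded initial density there is a continuum of regular solutions with mutually singular laws. Each is a limit in law of solutions with forces in $C_b^\infty$ that converge to $F$ in all the spaces above.
\item Equation \eqref{pde} has a nonzero bounded solution with $u_0=0$. It satisfies $u\in L^\infty_tL^2_z$ and $\nabla_vu\in L^2$.
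\end{enumerate}
\end{theorem}

\begin{remark}
We do not decide the case $s=\frac1p-\frac23$, which includes $F\in L^{3/2}$. The counterexample depends on time, and the threshold for time-independent forces remains open. Our results concern bounded initial densities; nothing is claimed about a prescribed starting point.
\end{remark}

\subsection{Organization of the paper}

Section \ref{sec:pre} contains a compactness lemma and deterministic estimates for the impulses that a force gives to a path. Section \ref{sec:avg} proves the averaging estimate and applies it to regular solutions. Theorems \ref{main} and \ref{dist} are proved in Section \ref{sec:wp}, and Theorem \ref{counter} in Section \ref{sec:counter}.

\section{Preliminaries}\label{sec:pre}

In this section we fix notation and collect the elementary tools. We write $p'=p/(p-1)$ and $\osc_Jg=\sup_{r,t\in J}|g_t-g_r|$. For laws on path space, $\mathbf d(P,Q)$ is the supremum of $|P(\Gamma)-Q(\Gamma)|$ over $1$-Lipschitz $\Gamma$ with $|\Gamma|\le1$. This is a complete metric for weak convergence.

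\subsection{Smooth drifts and compactness}

We call $b$ \emph{smooth} if $b$ and each of its derivatives in $z$ are bounded by $C(t)\langle z\rangle$ for some $C\in L^1(0,T)$. Then \eqref{sde} generates a flow of diffeomorphisms. By a change of variables, an initial density $g_0$ evolves into
\begin{equation}\label{density}
g_t(z)=\E\Big[g_0(\hat Z_t)\exp\Big(-\int_0^t\div_vb(t-r,\hat Z_r)\,\dif r\Big)\Big],
\end{equation}
where $\hat Z_0=z$, $\dif\hat X_r=-\hat V_r\dif r$ and $\dif\hat V_r=-b(t-r,\hat Z_r)\dif r+\sqrt2\,\dif\hat W_r$. In particular, $\|g_t\|_\infty\le\|g_0\|_\infty$ if $\div_vb=0$.

\begin{lemma}\label{compact}
Let $b^n$ be smooth drifts with $b^n\to b$ in $L^1_{\loc}$ and $\sup_n\mathcal G(b^n)<\infty$. Suppose that the corresponding solutions $Z^n$ have the same initial law and have densities bounded by $K$. Then
\begin{equation}\label{noescape}
\sup_n\E\sup_{t\le T}\log\big(\langle Z^n_t\rangle/\langle Z^n_0\rangle\big)<\infty.
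\end{equation}
The laws of $Z^n$ are tight, and every limit point is the law of a regular solution with drift $b$ and densities bounded by $K$.
\end{lemma}

\begin{proof}
It\^o's formula for $\log\langle z\rangle$ bounds the expectation in \eqref{noescape} by $C+(1+K)\mathcal G(b^n)$. Given $R,\eps>0$, choose a continuous, compactly supported $\bar b$ with $\|b-\bar b\|_{L^1([0,T]\times B_R)}\le\eps$. Then
$$\limsup_n\E\Big[\one_{\{\sup|Z^n|<R\}}\int_0^T|b^n-\bar b|(t,Z^n_t)\,\dif t\Big]\le K\eps.$$
Together with \eqref{noescape}, this gives tightness of $(Z^n,W)$. A limit point $(Z,W)$ inherits the density bound, and $W$ is a Brownian motion for the joint filtration. Passing to the limit in $V^n_t-V^n_0-\int_0^t\bar b(r,Z^n_r)\dif r-\sqrt2W_t$, and then letting $\eps\to0$ and $R\to\infty$, shows that $(Z,W)$ solves \eqref{sde}.
\end{proof}

\subsection{Impulses along a path}

Let $F=\sum_{j\ge0}F_j$ be the Littlewood--Paley decomposition in $x$. For $j\ge1$, $F_j$ has spectrum in $\{2^{j-1}\le|\xi|\le2^{j+1}\}$. Put $F_{\le n}=\sum_{j\le n}F_j$. In this subsection $F\in L^p_t\bB^s_p$ globally, with \eqref{range}, so that $\|F_j\|_{L^p_{t,x}}\lesssim2^{-js}$. Condition \eqref{range} says that $a:=s+1/p'>1/3$. Decreasing $s$ if necessary, we fix once and for all
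$$\tfrac13<\alpha<a\le\tfrac12.$$

A \emph{path} is a continuous $Z=(X,V)$ with $\dot X=V$. For an interval $J$, define its \emph{impulses}
\begin{align*}
\kappa_j(J)&:=\sup_{r,t\in J,\ |y|\le2^{-j}}\Big\{\Big|\int_r^tF_j(u,X_u+y)\,\dif u\Big|+2^{-j}\Big|\int_r^t\nabla F_j(u,X_u+y)\,\dif u\Big|\Big\},\\
\Theta_n(J)&:=\sum_{j\ge0}\min(1,2^{j-n})\,\kappa_j(J).
\end{align*}
They are monotone and subadditive in $J$. Bernstein's inequality gives, for every path,
\begin{equation}\label{crude}
\kappa_j(J)\le C2^{j(d/p-s)}|J|^{1/p'}\|F\|_{L^p_t\bB^s_p}.
\end{equation}
We say that $Z$ is \emph{driven by $F$ with remainder $\Xi$} if, for some sequence $n_k\to\infty$ and all $t$,
$$V_t-V_0-\Xi_t=\lim_k\int_0^tF_{\le n_k}(u,X_u)\,\dif u.$$

\begin{lemma}\label{twopath}
Let $N=2^n$, and let $Z$ be driven by $F$ with remainder $\Xi$.
\begin{enumerate}[\rm(i)]
\item If $D\in C^1(J)$ and $|D|\le1/N$ on $J=[r,t]$, then
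$$\Big|\int_JF_{\le n}(u,X_u+D_u)\,\dif u-\big[V-\Xi\big]_r^t\Big|\le\Theta_n(J)\Big(2+N\int_J|\dot D|\Big).$$
\item Let $Z'$ be driven by $F$ with remainder $\Xi'$, and let $|X'-X|\le1/N$ on $J$. If $\Theta_n(J)\le\Theta$ for both paths and $N|J|\Theta\le1/2$, then
$$\osc_J(V'-V)\le10\,\Theta+2\osc_J(\Xi'-\Xi).$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $A(u,y)=\int_r^uF_{\le n}(u',X_{u'}+y)\dif u'$. Then $|\nabla_yA|\le N\Theta_n(J)$ for $|y|\le1/N$. The frequencies $j>n$ give $|A(t,0)-[V-\Xi]_r^t|\le\Theta_n(J)$. The claim follows from
$$\int_JF_{\le n}(u,X_u+D_u)\,\dif u=A(t,D_t)-\int_J\nabla_yA(u,D_u)\dot D_u\,\dif u.$$

(ii) Let $D=X'-X$ and $o=\osc_J\dot D$. Comparing $\dot D$ with its mean gives $\int_J|\dot D|\le2/N+|J|o$. On subintervals of $J$, apply (i) to $(Z,D)$ and to $(Z',0)$, noting that the second application costs only $\Theta$. We obtain $o\le5\Theta+N|J|\Theta\,o+\osc_J(\Xi'-\Xi)$.
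\end{proof}

For $\gamma\in(0,1/3]$, let $\cP^\gamma_j$ be the partition of $[0,T]$ into $\lceil T2^{j(1-\gamma)}\rceil$ equal intervals. Set
$$\cN_\gamma:=\sup_{j\ge0}\,2^{j\alpha}\Big(\sum_{I\in\cP_j^\gamma}\kappa_j(I)^p\Big)^{1/p}.$$

\begin{lemma}\label{windows}
For every path, every interval $J$ and all $j,n\ge0$,
\begin{align}
\kappa_j(J)&\le C\cN_\gamma\,2^{-j\alpha}\big(1+|J|2^{j(1-\gamma)}\big)^{1/p'},\label{single}\\
\Big(\sum_{I\in\cP_n^{1/3}}\Theta_n(I)^2\Big)^{1/2}&\le C\cN_{1/3}\,2^{-n\alpha}.\label{square}
\end{align}
\end{lemma}

\begin{proof}
The first bound follows from subadditivity and H\"older's inequality. For the second, consider $\cP^{1/3}_j$ and $\cP^{1/3}_n$. An interval of the coarser partition meets at most $C2^{2|j-n|/3}$ intervals of the finer one, and an interval of the finer partition meets at most $C$ of the coarser one. By Cauchy--Schwarz and $\ell^p\subset\ell^2$,
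$$\Big(\sum_{I\in\cP_n^{1/3}}\kappa_j(I)^2\Big)^{1/2}\le C2^{|j-n|/3}2^{-j\alpha}\cN_{1/3}.$$
Multiply by $\min(1,2^{j-n})$ and sum, using $1/3<\alpha<2/3$.
\end{proof}

\section{Velocity averaging along rough trajectories}\label{sec:avg}

In this section we prove that $\cN_{1/3}$ is finite along any regular solution. Individual trajectories are far from straight lines. However, averaging only requires that two trajectories be nearly straight \emph{relative to each other} while they are close.

\subsection{The linear estimate}

Let $\pi$ be a finite measure on a space carrying a path $Z$. We assume that $|V|\le R$, and that the image of $\pi$ under $Z_t$ is at most $K\dif z$ for every $t$. Let $\sigma$ be a measurable function with values in $[0,T]$. We call $\pi$ \emph{$(N,\theta)$-straight on $I$ up to $\sigma$} if, for $\pi\otimes\pi$-a.e.\ pair $(Z,\sigma)$, $(Z',\sigma')$ and every interval $J\subset I\cap[0,\sigma\wedge\sigma']$,
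$$\sup_J|X'-X|\le1/N\quad\Longrightarrow\quad\osc_J(V'-V)\le\theta.$$
We omit $\sigma$ when $\sigma\equiv T$.

\begin{lemma}\label{linear}
Let $\pi$ be $(N,\theta)$-straight on $I$, and let $1\le p\le2$. If $G\in L^p(I\times\R^d)$ has spatial spectrum in $\{N/2\le|\xi|\le2N\}$, then
$$\int\Big|\int_IG(t,X_t)\,\dif t\Big|^p\dif\pi\le C\Big[\log\Big(2+\frac1\theta\Big)\Big(\frac1N+\theta|I|\Big)\Big]^{p-1}\|G\|_{L^p}^p,$$
where $C=C(d,p,K,R)$.
\end{lemma}

\begin{proof}
Let $\Pi$ be a smooth, even Fourier multiplier at scale $N$, equal to $1$ on this annulus and supported in $\{N/4\le|\xi|\le4N\}$. The operator $G\mapsto\int_I(\Pi G)(t,X_t)\dif t$ maps $L^1$ to $L^1(\pi)$ with norm at most $CKR^d$. By Riesz--Thorin, it suffices to bound it on $L^2$.

We argue by duality. Take a real $\zeta\in L^\infty(\pi)$. Let $\mu_t\in L^1\cap L^\infty(\R^{2d})$ be the density of the image of $\zeta\pi$ under $Z_t$, and let $\rho_t=\int\mu_t\,\dif v$. We must prove
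\begin{equation}\label{dual}
\int_I\|\Pi\rho_t\|_2^2\,\dif t\lesssim\log\Big(2+\frac1\theta\Big)\Big(\frac1N+\theta|I|\Big)\|\zeta\|_{L^2(\pi)}^2.
\end{equation}

{\bf Step 1.} We first find a positive kernel. Let $\psi=\psi_0*\psi_0$, where $\psi_0\ge0$ is smooth, even, supported in $B_{1/4}$ and of integral one. Then $\hat\psi\ge0$, and $\hat\psi\ge c$ on $B_4$. Put $\psi_N=N^d\psi(N\cdot)$ and
$$\cK(y,w):=-N^{-2}\,\frac{w\cdot\nabla^2\psi_N(y)\,w}{|w|^{d+1}},\qquad Q_t:=\iint\cK(z'-z)\mu_t(z)\mu_t(z')\,\dif z\dif z'.$$
Take the Fourier transform in $x$, and write $w=re$ with $r\in\R$ and $|e|=1$. Since $|w|^{-d-1}(\xi\cdot w)^2\dif w=\frac12(\xi\cdot e)^2\dif r\dif e$,
$$Q_t=c\int\hat\psi(\xi/N)\int_{S^{d-1}}\frac{(\xi\cdot e)^2}{N^2}\int_{e^\perp}\Big|\int_\R\hat\mu_t(\xi,v+re)\,\dif r\Big|^2\dif v\,\dif e\,\dif\xi.$$
As $\mu_t$ is supported in $\{|v|\le R\}$, Cauchy--Schwarz bounds the integral over $e^\perp$ from below by $cR^{1-d}|\hat\rho_t(\xi)|^2$. Hence $Q_t\gtrsim\|\Pi\rho_t\|_2^2$.

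{\bf Step 2.} We now integrate the kernel along a pair of paths. With $D=X'-X$,
$$\int_IQ_t\,\dif t=\iint\zeta\zeta'\,k\,\dif\pi\dif\pi,\qquad k:=\int_I\cK(D_t,\dot D_t)\,\dif t.$$
Let $\chi$ be a smooth cutoff, equal to $1$ on $B_1$ and supported in $B_2$. Set
$$h(w):=\big(1-\chi(w/\theta)\big)\frac w{|w|^{d+1}},\qquad\Phi(y,w):=-N^{-2}\nabla\psi_N(y)\cdot h(w).$$
Then $\cK=\chi(w/\theta)\cK+w\cdot\nabla_y\Phi$. For $|w'-w|\le\theta$,
\begin{equation}\label{hbound}
|h(w')|\lesssim(|w|+\theta)^{-d},\qquad|h(w')-h(w)|\lesssim\theta(|w|+\theta)^{-d-1}.
\end{equation}
Define
$$\Lambda(y,w):=N^d\one_{\{|y|\le1/N,\ |w|\le2R\}}\Big[(|w|+\theta)^{-d}+\theta^{-1}|w|^{1-d}\one_{\{|w|\le2\theta\}}\Big].$$
We have $\|\Lambda\|_{L^1}\lesssim\log(2+1/\theta)$, and $|\chi(w/\theta)\cK|\lesssim\theta\Lambda$ for $|w|\le2R$.

Let $J$ be a component of $\{t\in I:|D_t|<1/N\}$, and let $w_J$ be one of the values of $\dot D$ on $J$. By straightness, $|\dot D-w_J|\le\theta$ on $J$. Hence \eqref{hbound} gives, on $J$,
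$$\Big|\dot D_t\cdot\nabla_y\Phi(D_t,\dot D_t)-\frac{\dif}{\dif t}\Phi(D_t,w_J)\Big|\lesssim\theta\Lambda(D_t,\dot D_t).$$
At an endpoint $t$ of $J$, the quantity $\Phi(D_t,w_J)$ vanishes unless $t\in\partial I$. In that case it is $O(N^{-1}\Lambda(D_t,\dot D_t))$. Summing over the components,
$$|k|\lesssim\theta\int_I\Lambda(Z'_t-Z_t)\,\dif t+\frac1N\sum_{t\in\partial I}\Lambda(Z'_t-Z_t).$$
The right side is symmetric in the two paths. Its integral with respect to either of them is at most $K\|\Lambda\|_{L^1}(\theta|I|+2/N)$. Schur's test and Step 1 now give \eqref{dual}.
\end{proof}

\begin{lemma}\label{maximal}
Let $N=2^n$ with $n\ge1$, $\gamma\in(0,1/3]$, $L\ge1$ and $|I|\le N^{\gamma-1}$. If $\pi$ is $(N,LnN^{-\gamma})$-straight on $I$ up to $\sigma$, then
$$\int\kappa_n(I\cap[0,\sigma])^p\,\dif\pi\le Cn^42^{-n(p-1)}\|F_n\|_{L^p(I\times\R^d)}^p,\qquad C=C(d,p,K,R,L).$$
\end{lemma}

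\begin{proof}
Let $G$ be as in Lemma \ref{linear}, and let $\mathcal D_l$ be the partition of $I$ into $2^l$ equal intervals. An initial segment of $I\cap[0,\sigma]$ is the union of at most one interval from each $\mathcal D_l$, $l\le n$, and a part of an interval of $\mathcal D_n$. The latter has length at most $1/N$. Therefore
\begin{align*}
\sup_{r,t\in I\cap[0,\sigma]}\Big|\int_r^tG(u,X_u)\dif u\Big|^p\lesssim{}&n^{p-1}\sum_{l\le n}\sum_{J\in\mathcal D_l}\one_{\{\sigma\ge\sup J\}}\Big|\int_JG(u,X_u)\dif u\Big|^p\\
&+N^{1-p}\int_I|G(u,X_u)|^p\dif u.
\end{align*}
For each $J$, apply Lemma \ref{linear} to the restriction of $\pi$ to $\{\sigma\ge\sup J\}$. The bracket in that lemma is $O(n^2/N)$. So the $\pi$-integral of the left side is at most $Cn^4N^{1-p}\|G\|_{L^p}^p$.

We use this for $G=N^{-|\beta|}\partial^\beta F_n(\cdot,\cdot+y)$ with $|\beta|\le d+2$. By Bernstein's inequality, the $L^p$ norms of these functions are at most $C\|F_n\|_{L^p(I\times\R^d)}$. Averaging over $|y|\le1/N$ and applying the Sobolev embedding on this ball completes the proof.
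\end{proof}

\subsection{Impulses along a regular solution}

Let $Z$ be a regular solution and $\Omega_R=\{\sup_t|Z_t|\le R\}$. On $\Omega_R$ we may replace $F$ by $\chi_RF$, where $\chi_R\in C_c^\infty(\R^d)$ equals $1$ on $B_R$. All impulses below refer to this localized force, still written $F$.

\begin{proposition}\label{key}
Under {\bf (H)}, almost surely on $\Omega_R$, the path $Z$ is driven by $F$ with remainder $\Xi_t=\sqrt2W_t+\int_0^tb_0(r,Z_r)\dif r$, and $\cN_{1/3}<\infty$.
\end{proposition}

\begin{proof}
The density bound gives $\E[\one_{\Omega_R}\int_0^T|G(t,X_t)|^p\dif t]\lesssim\|G\|_{L^p}^p$ for every $G$. Since $F_{\le n}\to F$ in $L^p$, the first assertion follows. Also, $\int_0^T|F(t,X_t)|^p\dif t$ and $\int_0^T|b_0(t,Z_t)|^2\dif t$ are a.s.\ finite on $\Omega_R$. By L\'evy's modulus of continuity, there is an a.s.\ finite $C_\Xi$ such that, for $N=2^n$, $n\ge1$ and $\gamma\le1/3$,
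\begin{equation}\label{noise}
\osc_J\Xi\le C_\Xi\,nN^{(\gamma-1)/2}\le C_\Xi\,nN^{-\gamma}\qquad\text{if }|J|\le N^{\gamma-1}.
\end{equation}

{\bf Step 1.} Suppose that $\Omega_R$ is covered, up to a null set, by countably many events with the following property. The restriction $\pi$ of $\PP$ to the event is $(N,LnN^{-\gamma})$-straight on each interval of $\cP_n^\gamma$, for some $L$ and all large $n$. Lemma \ref{maximal} then gives
$$\int\sum_{I\in\cP_n^\gamma}\kappa_n(I)^p\,\dif\pi\lesssim n^42^{-nap}\qquad\text{for large }n.$$
Multiply by $2^{n\alpha p}$ and sum, using $\alpha<a$. With \eqref{crude} for the remaining $n$, we conclude that $\cN_\gamma<\infty$ a.s.\ on $\Omega_R$.

{\bf Step 2.} Let $\gamma_0=1/(1+p')\le1/3$, so that $(1-\gamma_0)/p'=\gamma_0$. If $|J|\le N^{\gamma_0-1}$, H\"older's inequality and \eqref{noise} give
$$\osc_JV\le\big(\|F(\cdot,X_\cdot)\|_{L^p_t}+C_\Xi\big)\,nN^{-\gamma_0}.$$
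Step 1 applies to the events on which the first factor is bounded. Hence $\cN_{\gamma_0}<\infty$.

{\bf Step 3.} Suppose $\cN_\gamma<\infty$ a.s.\ on $\Omega_R$, where $\gamma_0\le\gamma<1/3$. Let $\eps_0=\alpha-1/3$ and $\gamma'=\min(1/3,\gamma+\eps_0)$. We work on the event $\{\cN_\gamma+C_\Xi\le L\}$. For $|J|\le N^{\gamma'-1}$, estimate \eqref{single} gives
$$\Theta_n(J)\lesssim LN^{-\alpha+\eps_0/p'}\sum_j2^{-(j-n)\alpha}\min\big(2^{j-n},2^{(j-n)(1-\gamma)/p'}\big)\lesssim LN^{-1/3-\eps_0/2}.$$
The series is bounded because $(1-\gamma)/p'\le\gamma_0<\alpha<1$. Thus $N|J|\Theta_n(J)\lesssim LN^{-\eps_0/2}$, which is at most $1/2$ for large $n$. By Lemma \ref{twopath}(ii) and \eqref{noise}, the hypothesis of Step 1 holds with $\gamma'$. So $\cN_{\gamma'}<\infty$. After finitely many repetitions we reach $\gamma'=1/3$.
\end{proof}

\section{Uniqueness and global well-posedness}\label{sec:wp}

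In this section we show that a solution with $\cN_{1/3}<\infty$ can be tracked by a smooth equation at small entropy cost. Theorems \ref{main} and \ref{dist} follow from this.

\subsection{A coupling with the smoothed equation}

Let $F\in L^p_t\bB^s_p$ and $\bar b\in C_c^\infty$. Given an initial law, let $Q_n$ be the law of the solution of \eqref{sde} with drift $F_{\le n}+\bar b$.

\begin{proposition}\label{coupling}
Let $Z$ be an adapted path with this initial law, on a filtered space with a Brownian motion $W$. Let $\beta$ be progressively measurable with $\int_0^T|\beta_t|^2\dif t<\infty$ a.s. Suppose that, on an event $\Omega'$, the path $Z$ is driven by $F$ with remainder $\sqrt2W+\int_0^\cdot\beta$, and
$$\cN_{1/3}\le L,\qquad\int_0^T|\beta_t-\bar b(t,Z_t)|^2\dif t\le\eps.$$
Then, for all $n\ge n_0(L,\eps,\bar b,\alpha,T)$,
$$\mathbf d(\Law Z,Q_n)\le3\sqrt\eps+2\,\PP(\Omega'^c).$$
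\end{proposition}

\begin{proof}
Let $N=2^n$. Let $I_k=[t_k,t_{k+1}]$, $k\ge0$, be the intervals of $\cP_n^{1/3}$, of length $\tau\asymp N^{-2/3}$. We define $\tilde Z$ by $\tilde Z_0=Z_0$ and
$$\dif\tilde X_t=\tilde V_t\,\dif t,\qquad\dif\tilde V_t=\big(F_{\le n}(t,\tilde X_t)+\beta_t+\ell_t\big)\dif t+\sqrt2\,\dif W_t,$$
with the following adapted control $\ell$. Write $D=\tilde X-X$. On $I_k$, let $H$ be the cubic polynomial with $(H,\dot H)=(D,\dot D)$ at $t_k$ and $(H,\dot H)=(0,0)$ at $t_{k+1}$. Set $\ell=\ddot H$. With $e_k=|D_{t_k}|/\tau+|\dot D_{t_k}|$, we have on $I_k$
$$|H|/\tau+|\dot H|+\tau|\ell|\le Ce_k.$$

{\bf Step 1.} We show that $\tilde Z$ tracks $Z$ on $\Omega'$. Put $\vartheta_k=\Theta_n(I_k)$ and $\vartheta_{-1}=0$. By \eqref{square},
$$\sum_k\vartheta_k^2\le CL^2N^{-2\alpha},\qquad\omega_n:=N\tau\max_k\vartheta_k\le CLN^{1/3-\alpha}\to0.$$
We prove by induction that $e_k\le6\vartheta_{k-1}$ when $n$ is large. This holds for $k=0$. Assume it for $k$, so that $N\tau e_k\le6\omega_n$. Let $t\in I_k$ be such that $|D|\le1/N$ on $[t_k,t]$, and let $S=\sup_{[t_k,t]}|\dot D-\dot H|$. Lemma \ref{twopath}(i) gives
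$$S\le\vartheta_k\big(2+N\tau(Ce_k+S)\big)\le(2+C\omega_n)\vartheta_k+\omega_nS.$$
Hence $S\le3\vartheta_k$, and $|D|\le\tau(Ce_k+S)\le C\omega_n/N<1/N$ on $[t_k,t]$. By continuity, these bounds hold on all of $I_k$. Since $H$ and $\dot H$ vanish at $t_{k+1}$, we get $e_{k+1}\le2S\le6\vartheta_k$.

Consequently, on $\Omega'$,
$$\sup_t|\tilde Z_t-Z_t|\le CLN^{-\alpha},\qquad\int_0^T|\ell_t|^2\dif t\le\frac C\tau\sum_ke_k^2\le CL^2N^{2/3-2\alpha}.$$
Both quantities tend to zero, because $\alpha>1/3$.

{\bf Step 2.} We now remove the control. Let $c_t=\beta_t-\bar b(t,\tilde Z_t)+\ell_t$. For large $n$, we have $\sup|\tilde Z-Z|\le\sqrt\eps$ and $\int_0^T|c|^2\le4\eps$ on $\Omega'$. Let $\varsigma$ be the first time at which $\int_0^t|c|^2=5\eps$, or $T$ if there is none. Let $Z^*$ start from $Z_0$ and solve \eqref{sde} with drift $F_{\le n}+\bar b$ and noise $W+2^{-1/2}\int_0^{\cdot\wedge\varsigma}c$. Then $Z^*=\tilde Z$ on $\Omega'$.

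By Girsanov's theorem, $Z^*$ has law $Q_n$ under a probability $\mathbb Q$ such that the relative entropy of $\PP$ with respect to $\mathbb Q$ is at most $5\eps/4$. Pinsker's inequality gives $\mathbf d(\Law Z^*,Q_n)\le2\sqrt\eps$. Finally, $\mathbf d(\Law Z,\Law Z^*)\le\sqrt\eps+2\PP(\Omega'^c)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

{\bf Step 1.} We prove (i). Take two regular solutions with the same initial law and with densities bounded by $K$. Fix $\eps>0$. Choose $R$ so that $\PP(\Omega_R^c)\le\eps$ for both, and localize $F$ as in Section \ref{sec:avg}. Choose $\bar b\in C_c^\infty$ with $K\|b_0-\bar b\|^2_{L^2([0,T]\times B_R)}\le\eps^2$. By Markov's inequality and Proposition \ref{key}, there is $L$ such that each solution satisfies the hypotheses of Proposition \ref{coupling} with $\beta_t=b_0(t,Z_t)$ and $\PP(\Omega'^c)\le3\eps$. The law $Q_n$ is the same for both solutions. So their laws are at distance at most $6\sqrt\eps+12\eps$, and $\eps$ is arbitrary.

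{\bf Step 2.} We prove the existence statements in (ii). The mollifications $b^n$ of $b$ in $z$ are smooth, satisfy $\div_vb^n=0$, and have $\sup_n\mathcal G(b^n)<\infty$. By \eqref{density}, Lemma \ref{compact} and (i), the corresponding solutions converge in law to a regular solution. Formula \eqref{density} also defines solutions of the mollified PDE bounded by $\|u_0\|_\infty$. Any weak-$*$ limit of them is a bounded solution of \eqref{pde}.

Let $|B_R|^{-1}m^R_t$ be the density of the regular solution whose initial law is uniform on $B_R$. Then $m^R_t$ is the weak-$*$ limit of $z\mapsto\PP_z(\hat Z^n_t\in B_R)$. The reversed flows also preserve volume, so \eqref{noescape} applies to them, with initial law uniform on a ball $B_r$. This gives
\begin{equation}\label{conservative}
0\le\int_{B_r}(1-m^R_t)\,\dif z\le C_r/\log R\qquad\text{for large }R.
\end{equation}

{\bf Step 3.} We prove uniqueness for the PDE. Let $u$ be a bounded solution with $u_0=0$ and $|u|\le1/2$. Then $f=1\pm u$ solves \eqref{pde} with datum $1$. For a mollifier $\varrho_n$ on $\R^{2d}$, write
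$$[g]_n(t,x,v):=\int g(t,x+y+tw,v+w)\varrho_n(y,w)\,\dif y\dif w.$$
This operation commutes with $\partial_t+v\cdot\nabla_x$ and with $\nabla_v$. Hence $[f]_n$ solves \eqref{pde} with datum $1$ and with the smooth drift $\tilde b^n=[bf]_n/[f]_n$. Since $1/2\le f\le3/2$, we have $\tilde b^n\to b$ in $L^1_{\loc}$ and $\sup_n\mathcal G(\tilde b^n)<\infty$.

Let $\hat Z$ be the reversed process for $\tilde b^n$. By It\^o's formula,
$$r\mapsto[f]_n(t-r,\hat Z_r)\exp\Big(-\int_0^r\div_v\tilde b^n(t-r',\hat Z_{r'})\,\dif r'\Big)$$
is a positive local martingale, hence a supermartingale. By \eqref{density}, the solution with drift $\tilde b^n$ and initial law uniform on $B_R$ has density at most $|B_R|^{-1}[f]_n(t)$. Lemma \ref{compact} and (i) identify the limit of these solutions, and we obtain $m^R\le f$ a.e. This holds for both signs, so $|u|\le1-m^R$. Now \eqref{conservative} gives $u=0$. \qed

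\subsection{Proof of Theorem \ref{dist}}

The densities of $Z^m$ are bounded by $K=\|f_0\|_\infty$. Fix $\eps>0$, and choose $R$ with $\PP(\sup|Z^m|>R)\le\eps$ for all $m$. Replace $F^m$ and $F$ by $\chi_RF^m$ and $\chi_RF$ in the definition of the impulses. These forces are bounded in $L^p_t\bB^s_p$. Choose $L_0$ such that \eqref{noise} holds for $\Xi=\sqrt2W$ and $C_\Xi=L_0$, outside an event of probability $\eps$. Let $\pi$ be the restriction of $\PP$ to the complement of these two exceptional events.

{\bf Step 1.} We claim that $\pi(\cN_{1/3}>L)\le\eps$ for some $L$ independent of $m$. Let $j_0$ be large. By \eqref{crude}, there is an integer $M$, independent of $m$, such that $\kappa_j(J)\le2^{-j_0}$ for $j<j_0$ and $|J|\le T/M$. Let $\mathcal Q_j$ be the partition of $[0,T]$ into $\max(M,\lceil T2^{2j/3}\rceil)$ equal intervals, and put
$$\mathcal S(t):=\sup_{j\ge j_0}2^{j\alpha p}\sum_{I\in\mathcal Q_j}\kappa_j(I\cap[0,t])^p,\qquad\sigma:=\inf\{t:\mathcal S(t)\ge1\}\wedge T.$$
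Since $F^m$ is smooth, the terms of the supremum tend to zero uniformly in $t$. So $\mathcal S$ is continuous, and $\mathcal S(\sigma)\le1$.

Let $n\ge j_0$, $I\in\mathcal Q_n$ and $J\subset I\cap[0,\sigma]$. For $j\ge j_0$, H\"older's inequality gives $\kappa_j(J)\le C2^{-j\alpha}\max(1,2^{(j-n)/3})$. The terms $j<j_0$ contribute at most $2^{-n}$ to $\Theta_n(J)$. Thus $\Theta_n(J)\le C2^{-n\alpha}$, with $C$ independent of $j_0$, $M$ and $m$.

For large $j_0$, Lemma \ref{twopath}(ii) shows that $\pi$ is $(2^n,L_1n2^{-n/3})$-straight on $I$ up to $\sigma$, where $L_1$ is also independent of $j_0$, $M$ and $m$. Lemma \ref{maximal} yields
$$\pi\big(\mathcal S(\sigma)=1\big)\le\int\mathcal S(\sigma)\,\dif\pi\le C\sum_{n\ge j_0}n^42^{-n(a-\alpha)p}\le\eps,$$
if $j_0$ is large enough. Outside this event, $\sigma=T$ and $\mathcal S(T)<1$. We have $\mathcal Q_j=\cP_j^{1/3}$ for all but finitely many $j$, and \eqref{crude} covers the other $j$. The claim follows.

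{\bf Step 2.} Apply Proposition \ref{coupling} with $\beta=\bar b=0$. There is $n$, independent of $m$, such that
$$\mathbf d(\Law Z^m,Q^m_n)\le3\sqrt\eps+6\eps,$$
where $Q_n^m$ corresponds to the force $(\chi_RF^m)_{\le n}$. These forces converge in $L^p_tC^1_b$ as $m\to\infty$, so $Q^m_n$ converges. Therefore $(\Law Z^m)_m$ is a Cauchy sequence. Interlacing two approximating sequences shows that the limit depends only on $F$ and $f_0$. \qed

\section{Non-uniqueness below the threshold}\label{sec:counter}

In this section we prove Theorem \ref{counter}. We construct a force that transports a phase to infinite frequency at time $1$ and then brings it back, too quickly for the noise to erase it. At time $1$ the phase can be shifted by an arbitrary constant. Only the first coordinates are involved, and we write $X,V,W$ for them. We denote by $|y|_\T$ the distance from $y$ to $\mathbb Z$.

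\subsection{The force}

For $n\ge1$, set
$$\tau_n=n^{-2}4^{-n},\qquad t_n^\pm=1\pm\tau_n,\qquad h_n=n^{-6}8^{-n},\qquad k_n=\frac{2^n}{\tau_n-\tau_{n+1}},\qquad k_0=0.$$
Then $k_n\asymp k_n-k_{n-1}\asymp n^28^n$ and $h_n\le\tau_n/2$. Let $\eta$ be the function on $[0,2]\setminus\{1\}$ that is symmetric about $1$, equals $2$ on $[0,t_1^-]$, and is affine on each $[t_n^-,t_{n+1}^-]$, with $\eta(t_n^\pm)=2^n$. Its slope jumps by $k_n-k_{n-1}$ at $t_n^\pm$, and
\begin{equation}\label{eta}
\int_{t_n^-}^{t_n^+}\eta^2\,\dif t\lesssim\sum_{l\ge n}l^{-2}\lesssim\frac1n.
\end{equation}

Let $g_n$ be smooth, odd and $1$-periodic, with $|g_n|\le1$, $|g_n'|\le Cn^2$, and $g_n(y)=y$ for $|y|\le\frac12-\frac1{4n^2}$. Fix $\phi\in C_c^\infty((0,1))$ with $\phi\ge0$ and $\int\phi=1$. Define the pulses
$$P_n[t_0,m,c](t,x):=\frac{2^{-n}}{h_n}\,\phi\Big(\frac{t-t_0}{h_n}\Big)\,g_n(mx_1+c)\,e_1.$$
For $J\ge2$ and $c\in[0,1)$, set
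\begin{align*}
F&:=\sum_{n\ge1}\sum_\pm P_n[t_n^\pm,k_n-k_{n-1},0],\\
F^{J,c}&:=\sum_{n<J}\sum_\pm P_n[t_n^\pm,k_n-k_{n-1},0]+P_J[t_J^-,-k_{J-1},c]+P_J[t_J^+,-k_{J-1},0].
\end{align*}
The pulses in each sum have disjoint supports in time. In $F^{J,c}$, each corner of $\eta^J:=\min(\eta,2^J)$ is followed by one pulse, whose frequency $m$ is the jump of the slope at that corner.

Since $g_n$ has mean zero, $\|g_n(m\cdot+c)\|_{\bB^s_\infty}\lesssim n^2|m|^s$ for $|s|<1$ and $|m|\ge1$. So each pulse of level $n$ satisfies
$$\|P_n\|_{L^q_tL^\infty_x}\lesssim n^C8^{n(2/3-1/q)},\qquad\|P_n\|_{L^p_t\bB^s_\infty}\lesssim n^C8^{n(s+2/3-1/p)}.$$
Hence $F$ belongs to all the spaces in Theorem \ref{counter}, and $F^{J,c}\to F$ in each of them as $J\to\infty$.

\subsection{Proof of Theorem \ref{counter}}

{\bf Step 1.} Let $Z$ solve \eqref{sde} with force $F^{J,c}$ and with densities bounded by $K$. Consider the phase
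$$\Psi_t:=\eta^J(t)V_t-\dot\eta^J(t-)X_t.$$
For $n<J$,
$$\Psi_{t_n^-}=2^nV_{t_n^-}-k_{n-1}X_{t_n^-},\qquad\Psi_{t_n^+}=2^nV_{t_n^+}+k_nX_{t_n^+}.$$
Thus $Y_n:=\Psi_{t_n^+}-\Psi_{t_n^-}$ is a continuous functional of the path that does not depend on $J$ or $c$. By It\^o's formula,
$$Y_n-c=\sqrt2\int_{t_n^-}^{t_n^+}\eta^J\,\dif W+\sum_P\mathcal E_P.$$
The sum runs over the pulses $P=P_l[t_0,m,c']$ of $F^{J,c}$ with $t_0\in[t_n^-,t_n^+)$, and
$$\mathcal E_P:=\int\eta^J(t)\,e_1\cdot P(t,X_t)\,\dif t-(mX_{t_0}+c').$$

Work on $\{\sup|Z|<R\}$. During the pulse,
$$|2^{-l}\eta^J-1|\lesssim l^{-4},\qquad|m(X_t-X_{t_0})|\lesssim Rl^{-4}.$$
Suppose that $|mX_{t_0}+c'-\frac12|_\T\ge\frac1{2l^2}$ and that $l$ is large in terms of $R$. Then $mX_t+c'$ stays in one interval on which $g_l(y)-y$ is a constant integer. Hence $|\mathcal E_P|_\T\le C_Rl^{-4}$. By the density bound, the opposite inequality for $mX_{t_0}+c'$ holds with probability at most $C_RKl^{-2}$. Summing over $l\ge n$ and using \eqref{eta}, we obtain
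\begin{equation}\label{phase}
\E\big[\one_{\{\sup|Z|<R\}}\,|Y_n-c|_\T\big]\le C_{R,K}\,n^{-1/2}.
\end{equation}

{\bf Step 2.} We prove (i). Fix a bounded initial density. By Lemma \ref{compact}, for each $c$ a subsequence in $J$ converges to the law $\mathbf P^c$ of a regular solution with force $F$. The functional in \eqref{phase} is lower semicontinuous, so \eqref{phase} holds under $\mathbf P^c$. Thus $|Y_n-c|_\T\to0$ in $\mathbf P^c$-probability. Given two different values of $c$, pass to a subsequence in $n$ along which both convergences are almost sure. This shows that the two laws are mutually singular.

{\bf Step 3.} We prove (ii). Start the process at time $t_n^-$, with density
$$f_0=5\,\one_{[0,1]^{2d}}\,\one_{\{|2^nv_1-k_{n-1}x_1|_\T\le1/10\}}.$$
Then \eqref{phase} holds with $K=5$. The forces $F^{J,c}$ are bounded in $L^1_tL^\infty_x$, so $\sup|Z|$ is tight uniformly in $n$, $J$ and $c$. Hence we can fix $n$ so large that the limit laws satisfy
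$$\mathbf P^c\big(|\Psi_{t_n^+}-c|_\T\le\tfrac15\big)>\tfrac12\qquad\text{for }c=0\text{ and }c=\tfrac12.$$
These two events are disjoint and depend only on $Z_{t_n^+}$. So the densities $f^0$ and $f^{1/2}$ differ at time $t_n^+$. By weak continuity, they differ on an interval of times.

Both densities are bounded solutions of \eqref{pde} on $[t_n^-,2]$ with datum $f_0$. From the energy inequality for the smooth forces, they inherit the bounds $f^c\in L^\infty_tL^2_z$ and $\nabla_vf^c\in L^2$. The difference $u=f^0-f^{1/2}$, extended by zero to $t<t_n^-$, is the required solution. \qed

\end{document}
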